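# On Band Factorizations of Ribbon Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Markov theorem for Rudolph's braided surfaces in the four-ball. Two factorizations of braids into positive and negative half-twists define surfaces that are isotopic through ribbon surfaces if and only if they are related by Hurwitz moves, conjugations and stabilizations. In that case they have a common stabilization. For connected surfaces bounded by nontrivial knots or by non-split links, the same moves describe arbitrary smooth isotopy, once both factorizations have been multiplied by sufficiently many standard factors.

## Introduction

This paper concerns oriented surfaces in the four-ball and the factorizations of braids that describe them. A factorization of a braid into positive and negative half-twists (a *band factorization*) defines a surface in $B^4$, with one disc for each string and one half-twisted band for each factor. L. Rudolph [15] introduced these *braided surfaces* and proved that every oriented ribbon surface is isotopic to one of them. They include the pieces of complex curves studied in [16] and serve as branch sets for Lefschetz fibrations over the disc [14], [1].

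Rudolph's theorem is the analogue of Alexander's theorem on links. Three operations clearly preserve a braided surface: Hurwitz moves, simultaneous conjugation, and stabilization, which adds a string and a band. The problem of whether they suffice, that is, of finding the analogue of Markov's theorem, goes back to [15] and, as far as we know, has remained open. S. Kamada's Markov theorem [10] treats closed surfaces and passes through surface braids with non-simple branch points. M. Hughes [9] extended the existence theorem to surfaces that are not ribbon. N. Apostolakis, R. Piergallini and D. Zuddas [1] compare labelled braided surfaces with the help of additional covering moves, which change the surface and retain only a four-manifold branched over it.

We show that the three operations generate exactly *ribbon isotopy*, that is, isotopy during which the distance from the centre of the ball acquires no local maxima. This is the relation studied as 1-isotopy in [3], [1]. We then treat arbitrary smooth isotopies. Two connected braided surfaces bounded by nontrivial knots, or by non-split links with several components, are isotopic if and only if their factorizations become equivalent after multiplication by enough pairs $\sigma_i\cdot\sigma_i^{-1}$ on new strings. We do not decide whether these pairs are ever needed. That is the question of I. Bobtcheva and R. Piergallini [3] whether isotopic ribbon surfaces are always 1-isotopic.

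The proof constructs an inverse to Rudolph's construction. We keep the boundaries of the discs in the position of a trivial closed braid, and cut each band, however knotted and twisted, into half-twists joined by auxiliary strings. The resulting pictures are a variant of the arc presentations of P. Cromwell and I. Dynnikov [5], [6] and of Rudolph's fences [17]. Our invariance argument adapts the usual proof of the theorem on grid moves. The additional points are that the grid moves can be performed on factorizations, that the signs of the factors matter only through the framings of the bands, and that motions of the discs require no further move.

Section 1 contains the identities between factorizations that we need. In Section 2 we attach a class of factorizations to any system of bands on a fixed trivial braid. The Markov theorem is proved in Section 3, and arbitrary isotopies are considered in Section 4. Everything is smooth, and corners are rounded without mention.

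## §1. Calculus of band factorizations

**1.1. Band factorizations.** Let $D$ be an oriented disc and $Q$ a set of $n\ge1$ interior points. We regard the braid group $B_n$, with standard generators $\sigma_1,\dots,\sigma_{n-1}$, as the mapping class group of $(D,Q)$. An *arc* is a simple path that joins two distinct points of $Q$ and contains no others. It defines a half-twist $\tau_\alpha$, and $g\tau_\alpha g^{-1}=\tau_{g(\alpha)}$. We write $\alpha^\varepsilon$ for the letter $\tau_\alpha^\varepsilon$, where $\varepsilon=\pm1$.

Let $\mathcal S_n$ be the factorization semigroup on these letters in the sense of [13], with the empty word adjoined. Its defining relations are the Hurwitz moves
$$a\cdot b=(aba^{-1})\cdot a=b\cdot(b^{-1}ab).\tag{1.1}$$
Opposite letters do not cancel in $\mathcal S_n$. The *type* of $s\in\mathcal S_n$ is its orbit under simultaneous conjugation. A cyclic permutation of the letters preserves the type, since by (1.1) the element $a\cdot s$ is the conjugate of $s\cdot a$ by $a$.

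The types of $s\cdot\sigma_n^{\pm1}\in\mathcal S_{n+1}$, where $s$ is any representative of a given type, are the *stabilizations* of that type. We call $s$ and $s'$ *Markov equivalent*, and write $s\sim s'$, if their types are joined by a chain of stabilizations and inverse operations. The class of $s$ is denoted by $[s]$.

**1.2. Points on the front side.** Fix a square $P=[0,1]^2$ inside $D$, with coordinates $(x,y)$, and call $J=(0,1)\times\{0\}$ its *front side*. From now on the points of $Q$ lie in $\operatorname{Int}P\cup J$, and the interiors of all arcs lie in $\operatorname{Int}P$.

**Claim 1.1.** *Let $u\in Q\cap J$ be an end of the arc of exactly one letter of a word. Then the type of this word is a stabilization of the type obtained by deleting $u$ and this letter.*

*Proof.* Permute the letters cyclically so that this letter is the last. Join $u$ to $\partial D$ outside $P$, and remove from $D$ a thin neighbourhood of the path. The remaining disc contains all other points and arcs, and the last arc crosses its boundary once. So in suitable standard generators the last letter is $\sigma_{n-1}^{\pm1}$ and the others belong to $B_{n-1}$. ∎

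**Proposition 1.1.** *Markov equivalent types have a common iterated stabilization.*

*Proof.* Every stabilization of the type of $s$ is represented by a word $s\cdot\alpha^\varepsilon$, where $\alpha$ ends at a new point of $J$, because a conjugation of $s$ can be transferred to $\alpha$. Take two such words $s\cdot\alpha^\varepsilon$ and $s\cdot\beta^\delta$, with different new points. By Claim 1.1, $s\cdot\alpha^\varepsilon\cdot\beta^\delta$ is a stabilization of both. Thus an inverse stabilization followed by a stabilization can be replaced by two such operations in the opposite order. Repeating this, we move all stabilizations to the beginning of the chain. ∎

Let two arcs $\alpha,\beta$ meet only at a common end $u\in J$. Let $\gamma$ be obtained from $\alpha\cup\beta$ by pushing it off $u$ into $P$. The arcs $\tau_\alpha^{\pm1}(\beta)$ are the two ways of pushing $\alpha\cup\beta$ off $u$. So there is a sign $\kappa=\kappa(\alpha,\beta)$ such that
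$$\tau_\alpha^{\kappa}(\beta)=\gamma=\tau_\beta^{-\kappa}(\alpha),\tag{1.2}$$
the second equality being the braid relation. This sign depends only on whether $\alpha$ leaves $u$ to the left or to the right of $\beta$, and it is opposite in the two cases.

**Lemma 1.1.** *If no arc of the word $s$ ends at $u$, then for $\varepsilon=\pm1$*
$$\alpha^\kappa\cdot\beta^\varepsilon\cdot s\ \sim\ \gamma^\varepsilon\cdot s\ \sim\ \alpha^\varepsilon\cdot\beta^\kappa\cdot s,$$
*where $u$ is removed from $Q$ in the middle term. In particular, $\alpha^{+}\cdot\beta^{-}\cdot s\sim\alpha^{-}\cdot\beta^{+}\cdot s$.*

*Proof.* By (1.1) and (1.2),
$$\alpha^\kappa\cdot\beta^\varepsilon=\gamma^\varepsilon\cdot\alpha^\kappa,\qquad \alpha^\varepsilon\cdot\beta^\kappa=\beta^\kappa\cdot\gamma^\varepsilon .$$
Apply Claim 1.1 to $u$. For the last assertion take $\varepsilon=-\kappa$. ∎

The next lemma is a version, for factorizations, of the derivation of the exchange move for closed braids from Markov moves (see [2]).

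**Lemma 1.2.** *Let $u,v$ be neighbouring points of $Q\cap J$. Suppose that no arc of $s_1$ ends at $v$ and no arc of $s_2$ ends at $u$. Choose $u'\in J$ just on the other side of $v$, and let $s_1'$ be obtained from $s_1$ by sliding the ends at $u$ along $J$ to $u'$. Then $s_1\cdot s_2\sim s_1'\cdot s_2$, where on the right $u$ is replaced by $u'$ in $Q$.*

*Proof.* Add $u'$ to $Q$, and let $\mu$ be an arc from $u$ to $u'$ running close to $J$. The arcs of $s_1$ meet $\mu$ at most at $u$, and they all leave $u$ on the same side of $\mu$. By (1.2), there is a sign $\kappa$ such that $\tau_\mu^\kappa$ carries each arc of $s_1$ to the corresponding arc of $s_1'$. Hence
$$s_1\cdot s_2\sim\mu^\kappa\cdot s_1\cdot s_2=s_1'\cdot\mu^\kappa\cdot s_2\sim s_1'\cdot s_2 .$$
Here Claim 1.1 is applied first to $u'$ and then to $u$. ∎

**1.3. Banded unlinks.** A *band* on an oriented link is an embedded square that meets the link in two opposite sides, its *feet*, and along which surgery is compatible with the orientation. The *core* joins the midpoints of the feet, and the *cocore* joins the midpoints of the other two sides. Bands with a given core differ by full twists, and we call a choice among them a *framing* of the core.

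A *banded unlink* $(U,\mathbf b)$ is an oriented unlink $U\subset S^3$ with a finite system $\mathbf b$ of disjoint bands. *Ribbon equivalence* is generated by the following moves. They are the usual moves on banded links [18], [12], without the one that creates a local maximum.

- **(R0)** Ambient isotopy.
- **(R1)** Addition or deletion of a component $\partial\Delta$ and of one band joining it to another component. Here $\Delta$ is a disc that meets the other components and the bands only in a foot of this band.
- **(R2)** Choose a band $b$, and let $L$ be the result of surgery along $b$. Move the remaining bands, through systems of disjoint bands on $L$, to a position that is again disjoint from $b$.

Shrink $b$ towards its cocore and apply general position. Then (R2) splits into isotopies preserving $U$ and *passages*. In a passage, either a core crosses the cocore of $b$ once (a band swim), or an end of a core passes an end of that cocore (a band slide). The same holds for an isotopy on the link obtained by surgery along several bands.

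Identify $V=P\times S^1$ with a standard solid torus in $S^3$, in such a way that the circles $\{u\}\times S^1$, $u\in\partial P$, bound meridian discs $\Delta_u$ of the complementary solid torus. The core of the latter is the *axis*. The coordinate $\theta\in S^1$ is the *level*, and the discs $P\times\{\theta\}$ are the *pages*.

Put $O_q=\{q\}\times S^1$. For $q\in\operatorname{Int}P$, let $u\in J$ be the point with the same abscissa, and put
$$\Delta_q=([u,q]\times S^1)\cup\Delta_u .$$
This is a disc bounded by $O_q$. We normally take the points of $Q$ with distinct abscissae, so that these discs are disjoint.

A letter $\alpha^\varepsilon$ placed at level $\theta$ defines a half-twisted band with core $\alpha\times\{\theta\}$. Its framing is the one for which surgery inserts the braid $\tau_\alpha^\varepsilon$ into $Q\times S^1$. Placing the letters of a word $s$ at successive levels, we get a banded unlink $\hat s$.

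The braided surface $S(s)\subset B^4$ consists of the parallel discs $Q\times D^2$ in a smaller concentric ball identified with $D\times D^2$, continued outwards with the bands of $\hat s$ attached on the way. Its boundary is the closure of the product of the letters of $s$.

## §2. The factorization of a system of bands

In this section $Q\subset\operatorname{Int}P$ is fixed and $U=Q\times S^1$. The components of $U$ are called *poles*, and the annulus $W=J\times S^1$ is the *wall*. An *isotopy* of a system of bands takes place in $S^3$ and keeps $U$ in place. The feet may slide along $U$.

**2.1. Grids.** A *scaffold* is a finite system of disjoint simple paths in $V$ with ends on $U$, each of which is a *chain* of the form tread, riser, tread, …, riser, tread.

- A *tread* is a simple path in a page, with ends on $U\cup W$ and interior disjoint from $U\cup\partial V$.
- A *riser* is a path in $W$ transverse to the levels.

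A chain may consist of a single tread. A scaffold is a *grid* if each riser lies in a circle $O_u$, $u\in J$. A grid is *generic* if its treads have distinct levels and its risers lie in distinct circles. It is *signed* if each tread carries a sign.

A generic signed grid $G$ defines a word $s(G)$, up to cyclic permutation. To obtain it, add to $Q$ the points $u$ that carry risers, and read the treads in the order of their levels.

It also defines a system of bands $\mathbf b(G)$ on $U$. For each chain, take the union of the half-twisted bands of its treads and the discs $\Delta_u$ of its risers. Narrowing each $\Delta_u$ to a thin strip along the riser is an isotopy, after which the chain is the core of the band. Thus the signs determine a framing of $G$, and this framing makes sense for non-generic grids too.

Changing one sign from $-$ to $+$ adds a full twist, in the same sense for every tread. Hence *two choices of signs on a grid give the same framing if and only if they have the same sum on each chain.*

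We use two operations on scaffolds.

- A *deformation* is an isotopy through scaffolds that keeps the division into treads and risers.
- A *break* pulls an interior point of a tread to the wall within its page, keeping the tread simple. It then shifts one of the two halves slightly up or down and inserts a short vertical riser between them.

The inverse of a break is a *merging*. All these operations are isotopies, so they transport framings.

A *stair* is a tread that joins a lower riser to an upper one and can be pushed, in its page, onto a segment of the wall free of other risers. To *insert a stair* into a riser, break an adjacent tread very close to the riser and move the short half along the riser. The stair can be put at any level of the riser and can step to the left or to the right.

**Lemma 2.1.** *Let $G$ be a generic signed grid.*

*(i) A deformation through grids that keeps the signs preserves the framing and the class $[s(G)]$.*

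*(ii) After a break, give either half the old sign and the other half the sign $\kappa$ of (1.2). Then the framing and the class $[s(G)]$ are preserved. In particular, a stair of either sign can be inserted in any riser without changing the framing, the class or the other signs.*

*(iii) The class $[s(G)]$ depends on the signs only through the framing.*

*Proof.* (i) The narrowed bands vary continuously, so the framing is preserved. In a generic deformation the type of $s(G)$ can change only when two treads exchange levels or two risers exchange abscissae. In the first case the two treads are disjoint, and their letters commute. In the second case the two risers occupy disjoint intervals of levels. We can then write the cyclic word as $s_1\cdot s_2$, with the two treads of the first riser in $s_1$ and those of the second in $s_2$, and apply Lemma 1.2.

(ii) Let $\gamma^\varepsilon$ be broken into $\alpha^\kappa\cdot\beta^\varepsilon$, with the new riser on $O_u$. The other case is symmetric. The assertion about classes is Lemma 1.1.

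To find the framing, note that surgery along the union of the two bands and $\Delta_u$ amounts to closing up the string $u$ in the braid
$$\tau_\alpha^\kappa\tau_\beta^\varepsilon=\tau_\gamma^\varepsilon\tau_\alpha^\kappa .$$
The result is the two-string tangle $\tau_\gamma^\varepsilon$ with a curl. A band along $\gamma$ with $m$ half-twists gives the tangle $\tau_\gamma^m$. Hence $m=\varepsilon$, as required.

When a stair is inserted, we give it the sign $\kappa$. This sign is opposite for the two directions of the stair.

(iii) It suffices to interchange opposite signs on two consecutive treads of a chain. Let these be $\alpha^\varepsilon$ and $\beta^{-\varepsilon}$. Insert a stair $\mu^{-\varepsilon}$ in the riser between them, and move it next to $\alpha$. By Lemma 1.1 we may interchange the signs of $\alpha$ and $\mu$. Now move the stair next to $\beta$ and interchange the signs of $\mu$ and $\beta$. The signs of $\alpha,\mu,\beta$ have become $-\varepsilon,-\varepsilon,\varepsilon$. The stair has its original sign, so by (ii) it can be removed. ∎

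**2.2. The class of a framed scaffold.** Let $A$ be a framed scaffold in which every chain has a riser. Each riser is the graph of a function $x=\varphi(\theta)$ on an interval. Choose $\eta>0$ so that the strips $|x-\varphi(\theta)|<\eta$ are embedded in $W$ and pairwise disjoint.

An *approximation* of $A$ is a grid obtained by replacing each $\varphi$ with a step function that lies in its strip and has the same end values. The jumps are realized by stairs close to the wall. The framing of $A$ passes to an approximation by isotopy along the wall.

**Lemma 2.2.** *There are generic signed approximations $G$ that induce the framing of $A$, and the class $[A]=[s(G)]$ is the same for all of them. It is invariant under deformations and breaks, and under replacing a stair and its two risers by a single riser.*

*Proof.* Start with any signed approximation, and insert many stairs of both signs in each chain. By reversing the signs of some of these stairs we obtain any prescribed framing.

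Let $\psi_0,\psi_1$ be the step functions of two signed approximations inducing the given framing. By Lemma 2.1(i), we may assume that their jumps occur at different levels. For $0<t<1$ the functions $\psi_t=(1-t)\psi_0+t\psi_1$ define a deformation through grids. For $t$ close to $0$, the grid of $\psi_t$ is obtained from that of $\psi_0$ by inserting stairs and deforming, and similarly for $t$ close to $1$. By Lemma 2.1(i) and (ii), each of the two approximations has the same class and framing as the grid of $\psi_{1/2}$ with suitable signs. Lemma 2.1(iii) shows that the two classes agree. The choice of $\eta$ is immaterial, since an approximation for a smaller $\eta$ also serves for a larger one.

An approximation of $A$ deforms through grids to an approximation of any sufficiently close scaffold. So $[A]$ is constant in a deformation. A break of $A$ can be performed on a suitable approximation, and Lemma 2.1(ii) applies. Finally, once a stair has been made short by a deformation, the scaffolds with and without it have a common approximation. ∎

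If $A$ is itself a generic signed grid, then $[A]=[s(A)]$.

**2.3. Diagrams.** Project $V$ to the wall along the $y$-direction, and regard points with larger $y$ as lying behind. A system of bands in $\operatorname{Int}V$ is *in general position* if the following conditions hold.

- The cores and poles project to a diagram with only transverse double crossings, and the cores meet the poles transversally at their ends.
- The level has only nondegenerate critical points on the cores, none of them at an end.
- The crossings, critical points and ends all have different levels.

An *event* on a core is an extremum of the level, an end, or a point where it passes behind a core or a pole. Passing in front of a pole is not an event. Make the cores horizontal near the events, and push all their other parts forward onto the wall. This isotopy gives a framed scaffold with one short tread for each event. We call it the *scaffold of the system*.

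**Lemma 2.3.** *For every generic signed grid $G$ there is a system in general position whose scaffold has class $[s(G)]$, and which is isotopic to the narrowed system $\mathbf b(G)$ in the complement of the axis.*

*Proof.* Through each point of $Q$ draw the segment across $P$ parallel to the $y$-axis. After a deformation, the treads are transverse to these segments and the risers avoid them. Let $c$ be the number of points of a tread on the segments, ends included.

Suppose that $c\ge2$. Take a segment that meets the tread, and on it take the point $p$ of the tread with the least $y$. On at least one side of $p$ the tread goes on to meet the segments again. A point close to $p$ on that side can be pulled straight to $J$ without meeting the tread. Breaking there gives two treads, each with a smaller value of $c$. So we may assume that $c\le1$ for every tread. Such a tread can be deformed in its page so that $x$ is monotone along it.

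Break each tread again near its ends, and between the successive risers and poles that it passes behind. Choose the shifts so that the levels of the pieces vary monotonically. Each piece is now either a stair or accounts for exactly one event. Absorbing the stairs into risers, we obtain, up to deformation, the scaffold of a system in general position. By Lemmas 2.1 and 2.2, the class has not changed. ∎

**Lemma 2.4.** *If two systems in general position are isotopic in $\operatorname{Int}V$, then their scaffolds have the same class.*

*Proof.* A generic isotopy gives a deformation of the scaffolds, except at finitely many moments. In particular, an exchange of the levels of two separate events is a deformation. At an exceptional moment the diagram changes near a single point, where one of the following occurs:

- a degenerate extremum, or a cusp of the projection;
- an end that is horizontal, or tangent in projection to its pole;
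- a tangency of two branches, or a triple point;
- a branch passing through an extremum or through an end.

We sort these by the branch that lies farthest behind.

*(a) Only one core is involved, possibly with its own end.* On one side of the change there are two successive treads on this core, and we merge them. A maximum and a minimum give a stair. The crossing and the extremum of a small curl give an extremum. An extremum and an end give an end. A passage behind a pole followed by an end on that pole gives an end, since the merged tread can be turned around the pole in its page. In each case we obtain the other side of the change. If an end swings in front of its pole, the change is already a deformation.

*(b) The rear branch $\ell$ is a core, and it is tangent to another branch or has an extremum behind it.* In a tangency, the two treads by which $\ell$ passes behind the other branch and returns merge into a stair. For an extremum, merge its tread with the tread of the crossing. Both sides then give the same long tread passing behind the other branch.

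*(c) The rear branch $\ell$ is a core, and it passes behind an extremum, an end or a crossing $e$ of other branches.* Thus $\ell$ goes to the left of $e$ on one side of the change, and to the right of $e$ on the other.

By (b), we may insert cancelling pairs of crossings of $\ell$ below and above $e$. This reduces us to the case where $\ell$ enters the picture to the left of all the other branches and leaves it to their right. On one side of the change $\ell$ then passes behind all of them below $e$, and on the other side it does so above $e$. On each side, merge the treads of $\ell$ into one tread that goes around the back of the whole picture. If there are no branches to pass, this tread is a stair. It is disjoint from the tread of $e$, when $e$ has one, so the two sides differ by a deformation.

*(d) The rear branch is a pole with no end at this point.* The change is a deformation, since risers and treads close to the wall pass freely in front of poles.

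*(e) A branch passes in front of an end.* On one side of the change, the core passes behind this branch just before it ends. Merge these two treads. On both sides we now have a riser that runs through the picture, a second riser disjoint from it that stops, and a tread from the latter to the pole. These two scaffolds differ by a deformation.

It remains to compare the framings. In each case both the given isotopy and our sequence of operations can be confined to a ball that meets at most one pole. Take a piece of a core in this ball. The two edges of its band, continued along the pole if the piece ends there, form a two-string tangle with fixed end points. Their linking number is an isotopy invariant, and for a given core it determines the framing. So the two isotopies transport framings in the same way, and Lemma 2.2 completes the proof. ∎

**Theorem 2.1.** *Every system of bands $\mathbf b$ on $U$ is isotopic to $\mathbf b(G)$ for some generic signed grid $G$. The class*
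$$\Phi(U,\mathbf b)=[s(G)]$$
*depends only on the isotopy class of $\mathbf b$.*

*Proof.* Narrow the bands, push them off the axis and into $\operatorname{Int}V$, and put them in general position. Lemma 2.2 then gives $G$. By Lemmas 2.3 and 2.4, the class is invariant under isotopies that miss the axis.

A generic isotopy in $S^3$ carries a core across the axis finitely many times. Consider the system at such a moment. By an isotopy that preserves $U$ and the axis, we arrange that it leaves $V$ only along a strip around a diameter of one disc $\Delta_u$. We take $u\in J$ to the right of the rest of the diagram, and let the strip continue into $V$ along two treads. The systems just before and just after the crossing are obtained by replacing the diameter with one or the other arc of $O_u$.

Turn the first of these systems into a signed grid, keeping this arc as a riser and correcting the framing on other risers. The same treads and signs, with the complementary arc as the riser, give a signed grid for the second system. Indeed, the two bands are narrowings of one band containing $\Delta_u$. The two grids have the same word. ∎

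## §3. The Markov theorem

**3.1. Cancellations and passages.** We now let $Q$ vary. Push any points of $Q$ on $J$ slightly into $P$. Then $\hat s$ is given by a signed grid without risers, so
$$\Phi(\hat s)=[s].\tag{3.1}$$

**Claim 3.1.** *If $g$ is a diffeomorphism of $P$ fixed near $\partial P$, then $g\times\operatorname{id}$ preserves $\Phi$.*

*Proof.* It carries a signed grid to a signed grid whose word has the same type. ∎

**Lemma 3.1.** *Suppose that the bands meet the disc $\Delta_q$ of a pole $O_q$ only in their feet.*

*(i) If $O_q$ carries exactly one foot, then deleting $O_q$ and the corresponding band preserves $\Phi$.*

*(ii) If $O_q$ carries exactly two feet, belonging to different bands $b$ and $b'$, then replacing $O_q$, $b$ and $b'$ by the single band $b\cup\Delta_q\cup b'$ preserves $\Phi$.*

*Proof.* The bands can be pushed into $\operatorname{Int}V$ without crossing $\Delta_q$. Then no core passes in front of $O_q$. So in a fine approximation of the scaffold of the system, no tread meets the segment from $q$ to $J$ except at $q$. Slide $q$ along this segment to $J$. This does not change the type of the word.

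In case (i), Claim 1.1 removes $q$ and the first tread of its chain, then the next point and the next tread, and so on along the chain. What remains is the word of a grid for the other bands.

In case (ii), declare an arc of $O_q$ between the two feet to be a riser. The word is then that of a signed grid for the new system. ∎

**Lemma 3.2.** *The move (R2) preserves $\Phi$.*

*Proof.* Let $b$ be the band chosen in (R2). By Theorem 2.1, after an ambient isotopy preserving $U$ we have
$$b=b_0\cup\Delta_{u_1}\cup b_1\cup\dots\cup\Delta_{u_m}\cup b_m,$$
where each $b_i$ is the half-twisted band of a tread. Push the points $u_i$ slightly into $P$, and regard the circles $O_{u_i}$ as poles. The other bands are disjoint from $b$ before and after the move. So by Lemma 3.1(ii), this subdivision changes neither the initial nor the final value of $\Phi$.

The move is now an isotopy on the link obtained by surgery along all the $b_i$, and it splits into isotopies and passages. It is therefore enough to treat a passage across the band of a single letter $\alpha^\varepsilon$.

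After surgery along this band, the link contains the braid $\tau_\alpha^\varepsilon$ in a slab between two nearby pages. The cocore is the arc that joins the two moving strings in the middle page. At the critical moment one core touches this arc. Either it crosses the arc at an interior point, or it ends at an end of the arc.

We simplify this position by an isotopy that preserves the link and the cocore. Make the core horizontal near the point of contact, and lengthen the horizontal piece to a tread $\beta$ whose free ends lie on the wall. Push the other intersections of the cores with the middle page to the wall. After stretching a thin neighbourhood of this page along the braid, the cores meet the slab only in $\beta$ and in vertical risers. Outside the slab, turn the system into a signed grid with the correct framing.

The two sides of the passage are obtained by moving $\beta$ along the braid, down to the bottom of the slab or up to its top. This motion takes pages to pages, so it preserves the sign $\delta$ of $\beta$. The two words differ only in the subwords
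$$\beta_-^{\delta}\cdot\alpha^\varepsilon\qquad\text{and}\qquad\alpha^\varepsilon\cdot\beta_+^{\delta},$$
where $\beta_+$ is obtained from $\beta_-$ by transport along $\tau_\alpha^\varepsilon$. These subwords are equal by (1.1). ∎

**3.2. Motions of the unlink.** A *motion* of $U$ is a loop based at $U$ in the space of oriented unlinks with unnumbered components. By isotopy extension, homotopy classes of motions act on isotopy classes of systems of bands. We use the following result; see [8], [7], [4].

**Dahm–Goldsmith Theorem.** *The group of homotopy classes of motions of an oriented unlink $U\subset\mathbb R^3$ acts faithfully on the free group $\pi_1(\mathbb R^3\setminus U)$. Its image is generated by the Artin braid automorphisms and the permutations of the standard generators.*

**Lemma 3.3.** *Motions of $U=Q\times S^1$ preserve $\Phi$.*

*Proof.* Take the point at infinity on the back side $y=1$ of $\partial V$. A generic motion in $S^3$ misses it. The standard generators of the free group are dual to the discs $\Delta_q$. Braiding the points of $Q$ in $P$ induces the Artin automorphisms, and it preserves $\Phi$ by Claim 3.1. It remains to realize each transposition of neighbouring generators by a motion that preserves $\Phi$.

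Number the points $q_1,\dots,q_n$ by increasing abscissa, and put $\mathbf b$ in $\operatorname{Int}V$. Choose a point $q'$ with abscissa slightly larger than that of $q_{i+1}$, so close to $J$ that $\Delta_{q'}$ misses $\mathbf b$. Join $O_{q_i}$ to $O_{q'}$ by a band $c$ that avoids $\mathbf b$, the point at infinity and the interiors of all the discs. Then
$$E=\Delta_{q_i}\cup c\cup\Delta_{q'}$$
is an oriented disc disjoint from the other discs $\Delta_{q_j}$.

Let $h_t$ be an ambient isotopy supported near $E$ that turns $E$ within itself through a half-turn. Thus $h_1$ preserves $c$ and interchanges $\Delta_{q_i}$ and $\Delta_{q'}$. Since $h_t$ preserves $\partial E$, the family $h_t(\mathbf b)$ is a move (R2) with respect to $c$. Moreover, $h_1(\mathbf b)$ misses $\Delta_{q_i}$. Lemmas 3.1(i) and 3.2 give
$$\Phi(U,\mathbf b)=\Phi(U\cup O_{q'},\,\mathbf b\cup c)=\Phi(U\cup O_{q'},\,h_1(\mathbf b)\cup c)=\Phi(h_1(U),h_1(\mathbf b)).$$

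Finally, move the points back to the set $Q$ without changing the order of their abscissae. This preserves $\Phi$ by Claim 3.1. The resulting motion carries the system of oriented discs $\Delta_{q_j}$ to itself and interchanges the $i$-th and the $(i+1)$-st. So it induces the required transposition. ∎

We can now define $\Phi$ on an arbitrary banded unlink, by first carrying the unlink to the form $Q\times S^1$. By Lemma 3.3 and Claim 3.1, the result does not depend on the isotopy used.

**Proposition 3.1.** *The class $\Phi$ is an invariant of ribbon equivalence.*

*Proof.* Invariance under (R0) holds by the definition just given, and invariance under (R2) is Lemma 3.2. For (R1), first put the smaller banded unlink in standard position, with its bands in $\operatorname{Int}V$. In its complement, move the disc $\Delta$ onto a disc $\Delta_q$ with $q$ close to $J$, dragging the new band along. Then apply Lemma 3.1(i). ∎

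**3.3. Ribbon isotopies.** The surfaces below are compact, oriented and properly embedded in $B^4$. They miss the centre, and their boundaries may move in $S^3$ during an isotopy. The *height* is the distance from the centre.

A surface is *ribbon* if the height is a Morse function on it without interior local maxima. A *ribbon isotopy* is a generic isotopy in which the height has only minima, saddles, and births or deaths of pairs consisting of a minimum and a saddle.

The next lemma is the part of the standard theory of banded links [11], [18], [12] that does not involve maxima. We recall the argument.

**Lemma 3.4.** *If $S(s)$ and $S(s')$ are ribbon isotopic, then $\hat s$ and $\hat s'$ are ribbon equivalent.*

*Proof.* The bands of a banded unlink are also bands on the surgered link, with cores and cocores interchanged, and either description determines the other. In a passage, the core of one band meets the cocore of another. So the passages are the same in the two descriptions.

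Climb through the heights of a ribbon surface. On each regular cross-section we construct a system of bands whose surgery is an unlink. Between critical heights, carry the bands along by ambient isotopy. A critical point changes the cross-section inside a small ball. Just below a minimum this ball misses the link, and just below a saddle it is a neighbourhood of a band. Move the old bands off the ball, and at a saddle add the new band.

Two ways of moving the old bands off the ball differ by an isotopy on the lower link. At a minimum this isotopy can be kept off the ball. At a saddle it splits into isotopies and passages. A passage or a move (R1) made at a lower height takes place near an arc or a point, so it can be kept off the later balls. Hence the ribbon class obtained at the top is well defined.

This class does not change under a small perturbation of the surface. It does not change when two critical heights are interchanged, since we can use two disjoint balls. The birth of a minimum and a saddle is the move (R1). For the surface $S(s)$, the construction gives $\hat s$. ∎

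**Theorem 3.1.** *For band factorizations $s\in\mathcal S_n$ and $s'\in\mathcal S_{n'}$, the following conditions are equivalent:*

*(i) $s$ and $s'$ are related by Hurwitz moves, conjugations, stabilizations and inverse stabilizations;*

*(ii) their types have a common iterated stabilization;*

*(iii) the surfaces $S(s)$ and $S(s')$ are ribbon isotopic;*

*(iv) the banded unlinks $\hat s$ and $\hat s'$ are ribbon equivalent.*

*Proof.* Conditions (i) and (ii) are equivalent by Proposition 1.1.

The implication (i) $\Rightarrow$ (iii) is the observation of [15]. A conjugation is realized by moving the parallel discs $Q\times D^2$ together with the bands. A stabilization is the birth of a minimum and a saddle. For a Hurwitz move, attach one of the two bands at a lower height, and move the other band past it along the resulting closed braid.

The implication (iii) $\Rightarrow$ (iv) is Lemma 3.4. If (iv) holds, then (3.1) and Proposition 3.1 give
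$$[s]=\Phi(\hat s)=\Phi(\hat s')=[s'],$$
which is (i). ∎

**Remark 3.1.** In [3], [1], 1-isotopy is defined by deformations of embedded two-dimensional handlebodies without 2-handles. Such deformations create no maxima, and the moves in (i) are 1-isotopies. So for oriented braided surfaces, 1-isotopy lies between (i) and (iii), and Theorem 3.1 shows that it coincides with both.

## §4. Arbitrary isotopies

For $s\in\mathcal S_n$ and $k\ge0$, put
$$s^{(k)}=s\cdot\sigma_n\cdot\sigma_n^{-1}\cdot\sigma_{n+1}\cdot\sigma_{n+1}^{-1}\cdot\ldots\cdot\sigma_{n+k-1}\cdot\sigma_{n+k-1}^{-1}\in\mathcal S_{n+k}.$$
Each added pair will account for one local maximum that appears during an isotopy.

Let $S$ be a connected surface on which the height is a Morse function. From each interior local maximum, choose a path of strictly increasing height to $S^3$. By general position we may take these paths disjoint from each other and, apart from their initial points, from $S$. Remove a small cap around each maximum, and continue its boundary circle along the path as a thin tube. We call this operation *drilling*. The result is a ribbon surface $S^\circ$.

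**Lemma 4.1.** *Up to ribbon isotopy, $S^\circ$ does not depend on the paths.*

*Proof.* By general position it suffices to change one path at a time. Let $a,a'$ be two ascending paths from a maximum $p$. Let $T$ be the part of the surface above the height of $p$, after the other maxima have been drilled. We deform $a'$ into $a$ through ascending paths in the complement of $T$, leaving the upper end free.

We may assume that the two paths agree near $p$. Between critical heights the complement of $T$ is a product. So we can make $a'$ follow $a$ almost up to the next critical height, and then return to its old course along a nearly horizontal path $\lambda$. The critical point is a minimum or a saddle. Its small ball is therefore a neighbourhood of a point or of an arc in the three-dimensional cross-section, and $\lambda$ can be moved off this ball. We can then raise $\lambda$ past the critical height.

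After the last critical height, we push $\lambda$ out through $S^3$. The tube follows this deformation and acquires no critical points. ∎

To make a *hole* in a ribbon surface, create a cancelling saddle and maximum near a regular point, and drill the maximum. The regular points of a connected surface form a connected set. So by Lemma 4.1, the result does not depend on the point, up to ribbon isotopy.

A hole made close to the boundary is a boundary connected sum with an unknotted, untwisted annulus. The surface $S(\sigma_1\cdot\sigma_1^{-1})$ is such an annulus. Hence, if $S(s)$ is connected, $S(s^{(k)})$ is ribbon isotopic to $S(s)$ with $k$ holes.

**Theorem 4.1.** *Let $S(s)$ and $S(s')$ be connected.*

*(i) If they are smoothly isotopic, then $s^{(k)}\sim s'^{(k)}$ for some $k$. One may take for $k$ the largest number of local maxima present at one time in a generic isotopy between them.*

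*(ii) Conversely, suppose that their boundaries are non-split links other than the unknot, for example nontrivial knots. If $s^{(k)}\sim s'^{(k)}$ for some $k$, then the surfaces are smoothly isotopic.*

*Proof.* (i) Let $S_t$ be a generic isotopy, and let $m(t)\le k$ be the number of interior local maxima of $S_t$. For each $t$ at which the height is a Morse function, consider $S_t^\circ$ with $k-m(t)$ holes.

Away from the births and deaths of maxima, the ascending paths can locally be chosen to vary continuously with $t$. By Lemma 4.1, the ribbon isotopy class of our surface is locally constant there. When a saddle and a maximum are born, $S_t^\circ$ acquires a hole and $k-m(t)$ drops by one. So the class is constant throughout. Thus $S(s^{(k)})$ and $S(s'^{(k)})$ are ribbon isotopic, and Theorem 3.1 applies.

(ii) By Theorem 3.1, the two surfaces with $k$ holes are isotopic. The boundary of the first is the split union of $L=\partial S(s)$ and $k$ unknots. By hypothesis, these unknots are its only split unknotted components, and the same holds for the second surface. So the isotopy carries the boundaries of the holes to the boundaries of the holes.

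The surface $S(s)$ is recovered by adding a collar to $B^4$ and capping these circles with disjoint discs in $S^3\setminus L$. It remains to check that the result does not depend on the discs. This is the usual argument on trivial discs (cf. [11]). By cutting along innermost circles of intersection, we reduce to two systems that differ in a single disc, where the old and the new disc together form an embedded sphere disjoint from the other discs. Place this disc higher in the collar than the others. Since $L$ is non-split, the sphere bounds a ball in $S^3\setminus L$. At this height the other circles have already been capped, so the disc can be moved across the ball. ∎

**Problem.** Can one always take $k=0$ in Theorem 4.1(i)? By Theorem 3.1, this is the question of [3] for connected oriented surfaces. For the boundaries allowed in (ii), it is equivalent to the purely algebraic cancellation property
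$$s^{(k)}\sim s'^{(k)}\ \Longrightarrow\ s\sim s'.$$
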